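\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}

\newcommand{\PC}{\mathsf{PC}_{n,k}}
\newcommand{\bPC}{\mathsf{bPC}_{n,k}}
\newcommand{\Rc}{\mathsf{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\I}{\mathbb{I}}
\newcommand{\KL}{\mathbb{D}}
\newcommand{\h}{\mathcal{H}}
\newcommand{\Ev}{\mathcal{E}}
\DeclareMathOperator{\tr}{tr}

\title{Each Saved Round of Pointer Chasing Costs $(n/k)\log k$ Bits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In $k$-step pointer chasing, each of two players holds $n$ pointers into the
other player's vertices, and they must find the vertex reached after $k$ steps.
With $k$ messages this takes $O(k\log n)$ bits. The problem is the standard
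example of the power of interaction, but the randomized cost of saving even one
message has been known only up to a logarithmic factor.

We show that for $k\le\sqrt n$, computing the parity of the last vertex with
$k-1$ messages takes $\Theta((n/k)\log k)$ bits. The previous lower bound was
$\Omega(n/k)$ and had been conjectured to be tight. For computing the vertex
itself, with $\log n\le k\le n^{1/100}$, we determine the tradeoff between rounds
and communication outside a constant-factor window around $\sqrt k$ rounds.
Above the window, $r<k$ messages cost $\Theta((k-r)(n/k)\log k)$ bits. Below it,
they cost $\Theta(n\log n)$ bits. The main step bounds how far ahead the players
can see by counting the short cycles of a random permutation.
\end{abstract}

\section{Introduction}

One of the first questions asked about Yao's two-party model \cite{Yao79} was how
much the players gain by taking turns. Papadimitriou and Sipser \cite{PS84}
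introduced pointer chasing to study it. Lower bounds for this problem have since
been applied to monotone circuits \cite{NW93}, graph streams \cite{GO16} and
distributed algorithms \cite{NDP11}.

Let $V_A$ and $V_B$ be disjoint copies of $[n]$, and let $V=V_A\cup V_B$. Alice
holds a function $X:V_A\to V_B$ and Bob holds a function $Y:V_B\to V_A$.
Together these form a map $\sigma:V\to V$. Fix $z_0\in V_A$ and put
$z_t=\sigma^t(z_0)$. The problem $\PC$ asks for $z_k$, and its Boolean version
$\bPC$ asks for the parity of $z_k$. We write $\Rc^r(f)$ for the public-coin
communication complexity of $f$ with error $1/3$ and at most $r$ messages. Alice
speaks first, and the answer must be determined by the transcript and the coins.

With $k$ messages the players can simply follow the path. Most work has
concerned what happens when they are one message short. Nisan and Wigderson
\cite{NW93} gave a protocol of cost $O((n/k+k)\log n)$ and a lower bound of
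$\Omega(n/k^2-k\log n)$. Klauck, Nayak, Ta-Shma and Zuckerman \cite{KNTZ07}
improved the upper bound to $O((n/k)(\log^{(k/2)}n+\log k)+k\log n)$, where
$\log^{(j)}$ is the iterated logarithm. The work of Klauck \cite{Kla00},
Yehudayoff \cite{Yeh20}, and Mao, Yang and Zhang \cite{MYZ25} brought the lower
bound to $\Omega(n/k+k)$. Some of these results are stated for $k$ messages with
Bob speaking first. For constant $k$, tight bounds for $\PC$ are due to
\cite{DJS98,PRV01}.

Mao, Yang and Zhang conjectured that $\Omega(n/k+k)$ is tight. Fischer, Oshman,
Ros\'en and Roth \cite{FORR25} proved that $\bPC$ needs $\Omega(k\log(n/k))$ bits
with any number of rounds, which refutes the conjecture for $k=n^\alpha$ with
$1/2<\alpha<1$. This left open the term $n/k$, which measures the effect of the
missing round. Our first result settles it.

\begin{theorem}\label{thm:one}
For all large $n$ and all $3\le k\le\sqrt n$,
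\[
 \Rc^{k-1}(\bPC)=\Theta\Big(\frac nk\log k\Big).
\]
The lower bound holds even if Bob may send an additional opening message.
\end{theorem}

Together with \cite{NW93,FORR25}, this gives
$\Theta((n/k)\log k+k\log n)$ for all $3\le k\le n^{1-\epsilon}$ and every fixed
$\epsilon>0$.

Much less is known about saving many rounds. Radhakrishnan, Reddy and Venkat
\cite{RRV26} proved an $\Omega(n\log n)$ bound for two rounds of interaction.
Zhang \cite{Zha26} recently solved the version with $k$ separate permutations
using $O(nk\log\log n)$ bits and only $O(\sqrt k)$ rounds. That paper notes that
for more rounds and general $k$, no $\Omega(n\log n)$ bound is known for any
variant, even far below $\sqrt k$ rounds. Our main result is the following
tradeoff.

\begin{theorem}\label{thm:main}
There is a constant $c$ such that the following hold for all large $n$ and all
$2\le r<k\le n^{1/100}$.
\begin{enumerate}
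\item[(a)] $\Rc^r(\PC)=\Omega\big(\frac{k-r}{k}\,n\log k\big)$.
\item[(b)] If $r\le\sqrt k/10$, then $\Rc^r(\PC)=\Theta(n\log n)$.
\item[(c)] If $r\ge c\sqrt k$, then
 $\Rc^r(\PC)=O\big(\frac{k-r}{k}\,n(\log k+\log\log n)\big)$.
\end{enumerate}
\end{theorem}

All implied constants are absolute. Parts (a) and (c) match when $k\ge\log n$.
In that range every saved round has the same price, until about $\sqrt k$ rounds
remain. Below that point it is optimal, up to a constant, to send an entire
input. Our lower bounds hold for bijections $X$ and $Y$, so part (b) also applies
to the version with $k$ permutations and answers the question in \cite{Zha26}.
Theorem~\ref{thm:main} concerns the output $z_k$, and we do not claim it for the
parity. We have not optimized the exponent $1/100$.

\section{Overview \& comparison with previous work}

\noindent{\bf Brief Summary:} We let the players publish every pointer that
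becomes $M$ times more likely than it was initially. A protocol of cost $C$
publishes $O(C/\log M)$ pointers in expectation. To save $s$ rounds, about $s$ of
these must lie on the part of the path that is still ahead. If each published
pointer lies there with probability $O(k/n)$, then $C=\Omega(s(n/k)\log M)$.
The work is in proving this estimate when $M$ is large.

\smallskip
\noindent{\bf More Detailed Account:} Fixing predictable coordinates and charging
them to an entropy deficiency is a technique from lifting theorems \cite{GPW17}.
It was applied to pointer chasing in \cite{MYZ25}, with constant $M$. There the
chance of stepping on a fixed pointer is bounded by $M$ times the density of such
pointers. This loses a factor $M$ in order to gain a factor $\log M$.

We use random bijections as inputs, as in \cite{AN21,RRV26}. The conditional
expectation of a permutation matrix is doubly stochastic, so it preserves the
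uniform distribution. Looking two steps ahead then removes the factor $M$. This
suffices for Theorem~\ref{thm:one}, where the players know very little about a
typical pointer.

For Theorem~\ref{thm:main}(a) they may know many bits of every pointer. They
could conceivably use these bits to locate a small set in which the path stays
for a long time, and then publish the pointers in that set. Such sets exist in
every input, so we must show that the players cannot find one. We first prove
that, from the speaker's point of view, the path is close to a Markov chain with
no large transition probability. For this we contract published edges, an
operation also used for connectivity in \cite{Zha26}. We remove correlations by
publishing a few random pointers, which is the pinning method of
\cite{Mon08,RT12}. We then show that any such chain predicts at least about
$\ln k$ cycles of length at most $k$, and that a slowly mixing chain predicts at
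least about $\frac32\ln k$. A random permutation has only about $\ln k$ such
cycles in expectation. Hence the players are unlikely ever to reach a slowly
mixing chain.

For part (b) we take $M=n^{1/100}$. We prove that the distance over which the
players can bias the chain grows by only a constant in each round. They therefore
gain $O(i)$ steps in round $i$, and $O(r^2)$ steps altogether.

Our protocols send short colours in place of pointers, following
\cite{NW93,DJS98,KNTZ07}. The $O(\sqrt k)$-round protocol uses the idea of
\cite{Zha26} of preparing colour classes that the path respects for many steps.
In our setting these classes must be built without layers and for arbitrary
functions.

\section{Preliminaries}

Throughout, $n$ is large, $\log$ has base two, and $o(1)$ tends to zero with $n$
uniformly in the other parameters. We write $x^+=\max(x,0)$.

\smallskip
\noindent\textbf{Communication complexity.} A protocol is a binary tree, its cost
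is its depth, and a message is a maximal run of bits sent by one player. In the
lower bounds, $X$ and $Y$ are independent uniform bijections. By fixing the coins
we may assume that the protocol is deterministic and is correct with probability
at least $2/3$. An \emph{edge} is a pair $(v,\sigma(v))$, and it belongs to the
player on whose side $v$ lies.

We will let the players toss further public coins and publish further
information. The \emph{record} is everything that is public. We repeatedly use
the \emph{rectangle property}: given the record, $X$ and $Y$ are independent, and
what one player publishes does not change the law of the other's input. This
remains true if we also condition on the presence of given edges, since that is
the intersection of an event about $X$ and an event about $Y$.

Since $Y\circ X$ is a uniform permutation, we have the following.

\begin{fact}\label{fact:cycles}
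The $k$-step path from a fixed vertex repeats a vertex with probability at most
$k/n$. The expected number of cycles of $\sigma$ of length at most $k$ is at most
$1+\ln k$.
\end{fact}

\noindent\textbf{Information theory.} We write $\h$ for entropy, $\I$ for mutual
information, $\KL$ for relative entropy and $\Delta$ for statistical distance. We
use the chain rules for $\I$ and $\KL$, and Pinsker's inequality in the form
$\Delta(P,Q)^2\le\KL(P\|Q)/2$. We also need an inequality for permanents.

\begin{fact}[Carlen, Lieb and Loss \cite{CLL06}]\label{fact:cll}
If $\pi$ is a uniform permutation of $[N]$ and
$f_1,\dots,f_N:[N]\to[0,\infty)$, then
$\E\prod_u f_u(\pi(u))\le\prod_u\big(\frac1N\sum_v f_u(v)^2\big)^{1/2}$.
\end{fact}

\begin{lemma}\label{lem:marginals}
If $\mu$ is a distribution on permutations of $[N]$ with marginals $\mu_u$, then
$\sum_u\KL(\mu_u\|\mathrm{unif})\le2\,\KL(\mu\|\mathrm{unif})$.
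\end{lemma}

\begin{proof}
Let $f(\pi)=\prod_u\sqrt{N\mu_u(\pi(u))}$. Jensen's inequality and
Fact~\ref{fact:cll} give
$\E_\mu\log f-\KL(\mu\|\mathrm{unif})\le\log\E_{\mathrm{unif}}f\le0$.
Finally, $\E_\mu\log f=\frac12\sum_u\KL(\mu_u\|\mathrm{unif})$.
\end{proof}

\section{Lower bounds for pointer chasing}

Section~\ref{sec:charge} bounds the number of edges that a protocol can make
predictable. Section~\ref{sec:one} applies this to one saved round, and
Section~\ref{sec:many} to many.

\subsection{Charging for predictable edges}\label{sec:charge}

At any time some edges have been \emph{announced}. Let $\mu$ be the law of
$(X,Y)$ given the record. Let $\nu$ be the uniform law on pairs of bijections
containing the announced edges, and put $\Phi=\KL(\mu\|\nu)$. Fix $M\ge8$.
Besides tossing public coins and sending ordinary bits, the players may make two
kinds of moves.

\begin{itemize}
\item In an \emph{announcement}, there is a public family of edge sets. No input
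in the support of $\nu$ contains two of them, and the actual input is known to
contain one. A player reveals which one, and its edges become announced.
\item In a \emph{test}, a player says whether an event $E$ holds, where
$\mu(E)>M\nu(E)$. If it does, the test \emph{succeeds}, and the player makes an
announcement whose edges imply $E$.
\end{itemize}

\begin{lemma}\label{lem:charge}
At the end of any bounded sequence of moves that includes at most $C$ ordinary
bits,
\[
 \E\Phi+\log(M/e)\cdot\E[\text{number of successful tests}]\le C.
\]
\end{lemma}

\begin{proof}
Initially $\Phi=0$, and public coins do not change it. Conditioning $\mu$ on a
bit increases $\Phi$ in expectation by the entropy of that bit. An announcement
conditions $\mu$ and $\nu$ on the same variable, so by the chain rule it does not
increase $\E\Phi$.

Consider a test with $\mu(E)=p$. The answer has entropy at most $p\log(e/p)$. If
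it is positive, replacing $\nu$ by $\nu(\cdot\mid E)$ decreases the relative
entropy by $\log(1/\nu(E))$. The following announcement does not increase its
expectation. It leaves the correct reference law, because its edges imply $E$.
The expected change is thus at most $p\log(e\nu(E)/p)\le-p\log(M/e)$. Summing
over the moves proves the lemma.
\end{proof}

\subsection{Saving one round}\label{sec:one}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:one}]
Let $\delta>0$ be a small constant. Put $M=8k^{1/5}$ and $a=\delta n/k$, and
suppose the protocol has cost at most $C=\delta^2(n/k)\log k$. Number its rounds
$0,\dots,k-1$, with Bob speaking in round $0$.

After the message of round $t\ge1$, the speaker announces the edge
$(z_{t-1},z_t)$. At the end of every round the speaker does the following. Let
$N$ be the current number of her unannounced edges. As long as some unannounced
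pair is one of her edges with conditional probability above $M/N$, she tests it,
and announces it if it is present. This terminates, since each test shrinks the
support of $\mu$ or announces an edge.

Let $F_t$ be the record after round $t$. Let $P_t$ be the conditional expectation,
given $F_t$, of the permutation matrix of the speaker of round $t$. Let $A_t$ be
the set of tails of the edges which that player has so far announced in tests.
For $t<0$, let $P_t$ be uniform and $A_t$ empty. Let $\Ev_t$ be the event that
$z_0,\dots,z_t$ are distinct, and that $z_j\notin A_{j-1}$ and $|A_j|\le a$ for
all $0\le j\le t$. It is determined by $F_t$.

On $\Ev_t$, each player has at least $n-a-k\ge n/2$ unannounced edges. Hence the
unannounced rows of $P_t$ and $P_{t-1}$ have entries at most $2M/n$. Moreover,
the law of $z_{t+1}$ given $F_t$ is the unannounced row
$\mu_t=P_{t-1}(z_t,\cdot)$. Let $\tau_t$ be the distance of $\mu_t$ from uniform
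on $\Ev_t$, and zero otherwise.

We first bound $\E\tau_t$. Clearly $\tau_0=0$. For $t\ge1$, condition on a record
$F_{t-1}$ in $\Ev_{t-1}$. By Lemma~\ref{lem:marginals}, Pinsker's inequality and
Cauchy--Schwarz, the distances of the unannounced rows of $P_{t-1}$ from uniform
sum to at most $a+k+\sqrt{n\Phi}$. Here $a+k$ accounts for the heads already
used. Each row is selected by $z_t$ with probability at most $2M/n$. So
Lemma~\ref{lem:charge} gives
\[
 \E\tau_t\le\tau:=2M\Big(\frac{a+k}{n}+\sqrt{C/n}\Big),
 \qquad\text{and}\qquad M\tau=O(\delta)+o(1).
\]

We now bound the probability that $\Ev_{k-1}$ fails. A repeated vertex has
probability at most $k/n$. By Lemma~\ref{lem:charge}, some $|A_t|$ exceeds $a$
with probability at most $5\delta$. Otherwise there is a $t$ for which
$\Ev_{t-1}$ holds and $z_t\in A_{t-1}$. The recently announced edges contribute
\[
 \sum_t\Pr[\Ev_{t-1},\ z_t\in A_{t-1}\setminus A_{t-3}]
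 \le\frac{2M}{n}\,\E\sum_t\mathbf 1_{\Ev_{t-1}}|A_{t-1}\setminus A_{t-3}|
 \le\frac{4Ma}{n}=O(\delta).
\]
For the older edges, let $t\ge3$ and condition on a record $F_{t-2}$ in
$\Ev_{t-2}$. The next two edges belong to different players. Since the columns of
$P_{t-2}$ sum to one, every vertex $v$ satisfies
\[
 \Pr[\Ev_{t-1},\ z_t=v\mid F_{t-2}]
 \le\sum_{u\text{ unannounced}}\mu_{t-2}(u)P_{t-2}(u,v)
 \le\frac{1+2M\tau_{t-2}}{n}.
\]
In the last step we used $\mu_{t-2}(u)\le1/n+(\mu_{t-2}(u)-1/n)^+$. Summing over
$v\in A_{t-3}$ and over $t$ gives at most $\delta(1+2M\tau)$ in expectation.

Thus $\Ev_{k-1}$ fails with probability $O(\delta)+o(1)$. The output is
determined by $F_{k-1}$, and on $\Ev_{k-1}$ the vertex $z_k$ is within
$\tau_{k-1}$ of uniform. The protocol is therefore correct with probability at
most $1/2+O(\delta)+o(1)$. For small $\delta$ this is a contradiction.
\end{proof}

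\subsection{Saving many rounds}\label{sec:many}

Let $k\le n^{1/100}$, $s=k-r\ge6$ and $8\le M\le n^{1/100}$. Put
\[
 \delta=10^{-3},\qquad m=\lceil n^{3/4}\rceil,\qquad
 \theta=n^{-1/4},\qquad \eta=n^{-1/5}.
\]
We consider an $r$-message protocol for $\PC$ of cost at most
$C=\delta(s/k)\,n\log M$, and append two empty messages to it.

\subsubsection{The augmented protocol}

\begin{definition}[Links]
A vertex is \emph{active} if no announced edge touches it. The \emph{link} of an
active vertex is the path of $\sigma$ from it to the next active vertex. It
belongs to the player on whose side it starts.
\end{definition}

We will announce only whole links.

\begin{observation}\label{obs:links}
The announced edges form disjoint paths of odd length, so both sides have the
same number $N$ of active vertices. Each player knows her links, and they match
her active vertices bijectively to those of the other player. Under $\nu$, the
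end of a given link is uniform among $N$ vertices.
\end{observation}

\begin{proof}
Suppose the announced edges form disjoint odd paths. A link alternates between
unannounced edges and maximal announced paths, and it begins and ends with an
unannounced edge. So it has odd length, and all its unannounced edges belong to
one player. Announcing it deactivates exactly its two ends and preserves the
invariant. For the last claim, permuting the active vertices as targets of that
player's bijection preserves $\nu$.
\end{proof}

Announcing a link leaves the other links of its owner unchanged, and merges the
adjacent links of the other player. To \emph{clean}, a player repeats the
following for as long as possible. If her link from $u$ ends at $v$ with
conditional probability above $M/N$, she tests this event, and announces the link
if it holds.

Let $F_i$ be the record after round $i$. Let $U_i$ be the set of active vertices
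at the start of round $i$, and put $N_i=|U_i|/2$. The links at that time are the
\emph{$i$-links}. The \emph{view} $G_i$ consists of $F_{i-1}$ and the input of the
speaker of round $i$. The other player is the \emph{listener}. For
$i=1,\dots,r+2$, round $i$ runs as follows.

\begin{enumerate}
\item If $N_i<n/2$, halt. Otherwise we say that round $i$ is \emph{reached}.
\item The speaker sends a bit, determined by $G_i$, saying whether to halt. We
specify this rule separately for parts (a) and (b).
\item The speaker sends her message from the original protocol.
\item She says whether the edge $(z_0,z_1)$ lies on a link, and if so announces
that link.
\item She cleans. A public uniform $j\in\{0,\dots,m-1\}$ is drawn. Then she does
the following $j$ times: pick a public uniform vertex on her side, announce its
link if it is active, and clean again.
\end{enumerate}

The link in step 4 belongs to the speaker. This is clear for $i=1$. Later, the
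edge $(z_0,z_1)$ lies in a path announced by the previous speaker, and such a
path can lie only inside a link of the present speaker. If this link exists, we
denote its end by $w_i$. It is the first active vertex among $z_1,z_2,\dots$, it
lies on the listener's side, and it is determined by $G_i$.

It is convenient to add a round $0$ in which Bob does nothing. Thus $F_{-1}$ and
$F_0$ are trivial and $U_0=U_1=V$. In every reached round $i\ge0$, the previous
cleaning or the initial uniformity gives
\begin{equation}\label{eq:flat}
 \Pr[\text{the listener's $i$-link from $u$ ends at $v$}\mid F_{i-1}]
 \le M/N_i\le2M/n.
\end{equation}

Let $D_i$ be the number of links announced in round $i$, and let $D=\sum_iD_i$.
Let $p_{\rm size}$ be the probability of halting in step 1. By
Lemma~\ref{lem:charge} and Markov's inequality,
\begin{equation}\label{eq:D}
 \E D\le\frac{C+2(r+2)}{\log(M/e)}+m(r+2)\le\frac{3\delta sn}{k},
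 \qquad p_{\rm size}\le6\delta.
\end{equation}

\subsubsection{Structural properties}

We show that paths behave as though their links were drawn independently. The
first lemma is the direct sum argument behind pinning \cite{Mon08,RT12}.

\begin{lemma}\label{lem:pin}
Let $W$ be a function of the inputs and of additional independent randomness. For
$v$ on the side of the speaker of round $i$, let $\lambda(v)$ be its link at the
end of that round. It is blank if $v$ is inactive or the protocol has halted.
Then $\sum_v\I[W:\lambda(v)\mid F_i]\le n\h(W)/m$.
\end{lemma}

\begin{proof}
Imagine running $m$ iterations in step 5. Let $F^{(j)}$ be the record after $j$
of them, and let $\lambda_j(v)$ be the link of $v$, or blank, at that time. The
next iteration reveals $\lambda_j(v)$ for an independent uniform $v$. Hence
\[
 \h(W)\ge\sum_{j<m}\I[W:F^{(j+1)}\mid F^{(j)}]
 \ge\frac1n\sum_{j<m}\sum_v\I[W:\lambda_j(v)\mid F^{(j)}].
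\]
The lemma follows because $F_i=(j,F^{(j)})$ for an independent uniform $j$.
\end{proof}

We apply this to two choices of $W=(W_0,W_1,\dots)$. The first is
$(z_0,\dots,z_k)$. The second lists, one after the other, the $k$-step paths from
two independent uniform vertices of $V$, which the players do not see. A position
$t$ is \emph{$i$-bad} if round $i$ is reached, $v=W_t$ is a listener's vertex in
$U_i$, and the laws of the $i$-link of $v$ given $F_{i-1}$ and given
$(F_{i-1},W_{\le t})$ are at distance more than $\theta$.

\begin{lemma}\label{lem:bad}
For either choice of $W$ and every $0\le i\le r+2$, the probability $p_i$ that
some position is $i$-bad is $O(Mk^3\theta\log n)$.
\end{lemma}

\begin{proof}
For $i\le1$, links are single edges of uniform bijections. Unless a vertex is
repeated, conditioning on $W_{\le t}$ moves the law of the next edge by at most
$2k/n<\theta$. So $p_0,p_1=O(k^2/n)$.

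Let $i\ge1$, and say that Alice speaks in round $i$. Let $B_t$ be the set of her
vertices $v$ for which the laws of $\lambda(v)$ given $F_i$ and given
$(F_i,W_{\le t})$ are at distance more than $\theta$. By Lemma~\ref{lem:pin} and
Pinsker's inequality,
\[
 \E|B_t|\le\frac{n\h(W)}{m\theta^2}=O(nk\theta\log n).
\]
If $t$ is $(i+1)$-bad, then $W_t\in B_t\subseteq U_i$. There are two cases.

Suppose an earlier position on the same path holds a vertex of $U_i$, and let
$t'$ be the last such position. The segment from $t'$ to $t$ is one of Bob's
$i$-links. It says nothing new about $X$, so $B_t=B_{t'}$. By the rectangle
property, this link has the same law given $(F_i,W_{\le t'})$ as given
$(F_{i-1},W_{\le t'})$. If $t'$ is not $i$-bad, then by \eqref{eq:flat} the link
ends in $B_{t'}$ with conditional probability at most $\theta+2M|B_{t'}|/n$.

Suppose there is no such position. Then the current path, up to $W_t$, is a final
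segment of one of Bob's $i$-links, and again says nothing new about $X$. On the
first path this gives $B_t=\emptyset$, which is impossible. On the second path it
gives $B_t=B_k$. Each vertex of the second path is uniform given the inputs, the
record and the first path. So the second path meets $B_k$ with probability at
most $(k+1)\E|B_k|/(2n)$.

A union bound over $t'$ now gives $p_{i+1}\le p_i+O(Mk^2\theta\log n)$. There are
at most $k$ rounds.
\end{proof}

\begin{definition}[Mixed and ideal walks]
Let round $i\ge1$ be reached, and condition on $F_{i-1}$. A \emph{mixed walk}
from a vertex of $U_{i-1}$ is a concatenation of $(i-1)$-links. For each player,
it either always uses her \emph{true} link, or always uses a \emph{fresh}
independent sample from the law of that link given $F_{i-1}$. This gives four
kinds of walks. The \emph{ideal walk of round $i$} is true for the speaker and
fresh for the listener.
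\end{definition}

The links announced in round $i-1$ are determined by $F_{i-1}$. So from a vertex
of $U_i$, the ideal walk alternates between true $i$-links of the speaker and
fresh $i$-links of the listener. For $i\ge2$, the kind with the opposite choices
is the ideal walk of round $i-1$.

In a pair of walks of the same kind, both walks use the same inputs and all fresh
samples are independent. Let $\epsilon_i(u,u')$ be the largest distance, given
$F_{i-1}$, between two kinds of pairs started at $(u,u')$, each walk being cut
after $k$ edges. Define $\epsilon_i(u)$ in the same way for a single walk. Let
$\epsilon_i^*$ be the distance, given $G_i$, between $(z_0,\dots,z_k)$ and the
$k$-step path that agrees with it up to $w_i$ and then follows the ideal walk.
These quantities are zero if round $i$ is not reached, and $\epsilon_i^*=0$ if
$w_i$ does not exist.

\begin{lemma}\label{lem:markov}
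Each of $\;n^{-2}\sum_{u,u'}\epsilon_i(u,u')$, $\;n^{-1}\sum_u\epsilon_i(u)$ and
$\epsilon_i^*$ has expectation at most $\eta$.
\end{lemma}

\begin{proof}
Couple a pair of entirely true walks with a pair of another kind, one link at a
time. Suppose they agree so far. By the rectangle property, a link that is true
in both has the same conditional law in both. A fresh link of the speaker is
within $\theta$ of the true conditional law unless the position is $(i-1)$-bad.
Here we use that round $i-1$ did not change the law of her input. A fresh link of
the listener is either already announced, or is within $\theta$ of the true
conditional law unless the position is $i$-bad.

Averaging over the starting vertices and using the triangle inequality, the first
expectation is $O(p_{i-1}+p_i+k\theta)$. By Lemma~\ref{lem:bad} this is
$O(n^{-0.21}\log n)\le\eta$. The second bound follows because
$\epsilon_i(u)\le\epsilon_i(u,u')$ and $|U_{i-1}|\ge n$. For the third, use the
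same coupling with $W=(z_0,\dots,z_k)$. Conditioning further on the speaker's
input does not change the conditional laws of the listener's links.
\end{proof}

A \emph{hit} in round $i$ is a position $t\in[k]$ that comes after the first
active position in $[k]$, and for which $z_t$ is deactivated in round $i$. Let
$H_i$ be the number of hits, and put $H=\sum_{i\le r+1}H_i$. The vertices
deactivated in round $i$ are determined by $G_i$ and the public coins of that
round. So when we estimate $\E H_i$, we may fix these vertices and replace the
path after $w_i$ by the ideal walk. By Lemma~\ref{lem:markov}, the error is at
most $k\eta$.

\begin{lemma}\label{lem:end}
The original protocol is correct with probability at most
$\Pr[\text{halt}]+2\,\E H/s+o(1)$.
\end{lemma}

\begin{proof}
Suppose that there is no halt, that $H\le s/2$, and that the output is $z_k$.
Round $i$ deactivates at most $1+H_i$ positions in $[k]$. So at the start of
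rounds $r+1$ and $r+2$, at least $s-1-H\ge2$ of them are active.

In one of these two rounds, say round $i$, the vertex $z_k$ lies on a link of the
speaker. Indeed, an active vertex is an end of a link of each player, and an
interior vertex of a listener's link remains inside a link of that player in the
next round. Let $u$ be the start of the speaker's $i$-link that contains the
output. It is determined by $G_i$. It occupies one of the last two active
positions in $[k]$ and lies on the speaker's side, so it comes after $w_i$.

By \eqref{eq:flat}, the ideal walk from $w_i$ visits $u$ within $k$ steps with
probability at most $2Mk/n$. The event we supposed therefore has probability at
most $2(2Mk/n+\eta)=o(1)$. Markov's inequality for $H$ finishes the proof.
\end{proof}

\subsubsection{Counting cycles}

For a reached round $i$, let $K_i(u,u')$ be the probability, given $G_i$, that the
ideal walk goes from $u$ to $u'$ in two $i$-links. Here $u$ and $u'$ range over
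the listener's vertices in $U_i$. By Observation~\ref{obs:links} and
\eqref{eq:flat}, $K_i$ is doubly stochastic with entries at most $M/N_i$.

Call a doubly stochastic matrix $K$ \emph{slow} if $\|f-Kf\|_2\le k^{-1/2}$ for
some real unit vector $f\perp\mathbf 1$. Put
\[
 \Lambda(K)=\sum_{3\le t\le k/M}\frac{\tr K^t}{t}.
\]

\begin{lemma}\label{lem:matrix}
Let $M^4\le k$, and let $K$ be an $N\times N$ doubly stochastic matrix with
entries at most $M/N$.
\begin{enumerate}
\item[(i)] $\Lambda(K)\ge\ln k-4\ln M-20$.
\item[(ii)] If $K$ is slow, then $\Lambda(K)\ge\frac32\ln k-6\ln M-20$.
\item[(iii)] If $K$ is not slow, then $\sum_{t=1}^kK^t(u,v)\le4k/N$ for all
$u,v$.
\end{enumerate}
\end{lemma}

\begin{proof}
The matrix $K$ is a contraction, and its Frobenius norm satisfies
$\|K\|_F^2\le M$. All its positive powers have entries at most $M/N$. For
$0<x\le1/2$, put
\[
 \rho=1-x,\qquad \Gamma=(I-\rho K)^{-1},\qquad
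 S=\Gamma K,\qquad T=\tr(K^\top S).
\]
Then $\|\Gamma\|\le1/x$, and so $T\le M/x$.

We first compare $T$ with $\tr(K^3\Gamma)$. For $K'\in\{K,K^\top\}$ and any
vector $g$,
\begin{equation}\label{eq:dirichlet}
 \|(I-K')g\|^2\le2\langle g,(I-K)g\rangle\le4\langle g,(I-\rho K)g\rangle.
\end{equation}
Apply this to the columns of $S$. Since $(I-\rho K)S=K$, we get
$\|(I-K')S\|_F\le2\sqrt T$. Since $K$ and $S$ commute,
\[
 \tr(K^3\Gamma)-T=\tr\big(K(K-K^\top)S\big)+\tr\big(K^\top(K-I)S\big).
\]
By Cauchy--Schwarz, the right side has absolute value at most
$6\sqrt{MT}\le6M/\sqrt x$.

Next we bound $T$ from below. We have $T=\sum_f\langle Kf,\Gamma Kf\rangle$ over
any orthonormal basis, and every term is nonnegative by \eqref{eq:dirichlet}. The
constant unit vector contributes $1/x$. Let $\gamma=k^{-1/2}$. If $f$ witnesses
that $K$ is slow, then $x\Gamma f-f=-\rho\Gamma(I-K)f$ has norm at most
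$\gamma/x$. Hence
\[
 x\langle Kf,\Gamma Kf\rangle\ge x\langle f,\Gamma f\rangle-2\gamma
 \ge1-3\gamma/x.
\]
So $T\ge d(x)/x$, where $d(x)=1+(1-3\gamma/x)^+$ if $K$ is slow and $d(x)=1$
otherwise. As $\rho^2\ge1-2x$, we conclude that
\[
 \sum_{t\ge3}\rho^{t-1}\tr K^t=\rho^2\tr(K^3\Gamma)
 \ge\frac{d(x)}x-4-\frac{6M}{\sqrt x}.
\]

Integrate this over $x_0\le x\le x_1$, where $x_0=M^2/k$ and $x_1=M^{-2}$. The
left side gives at most $\sum_{t\ge3}(1-x_0)^t\tr(K^t)/t$. Since $\tr K^t\le M$,
the terms with $t>k/M$ contribute at most $e^{-M}$. So the left side gives at most
$\Lambda(K)+1$. The two negative terms on the right lose at most $13$. The
integral of $1/x$ is $\ln k-4\ln M$, which proves (i). If $K$ is slow, then since
$x_0\le\gamma\le x_1$, we gain at least a further
\[
 \int_\gamma^{x_1}\Big(\frac1x-\frac{3\gamma}{x^2}\Big)dx
 \ge\tfrac12\ln k-2\ln M-3.
\]
This proves (ii).

For (iii), write row $u$ of $K$ as $\mathbf 1/N+f$ and column $v$ as
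$\mathbf 1/N+g$. Then $f,g\perp\mathbf 1$ and $\|f\|^2,\|g\|^2\le M/N$. On
$\mathbf 1^\perp$, the inverse of $I-K$ has norm at most $\sqrt k$. Therefore
\[
 \sum_{t=2}^kK^t(u,v)
 =\frac{k-1}N+\big\langle f,(I-K^{k-1})(I-K)^{-1}g\big\rangle
 \le\frac{k+2M\sqrt k}{N}.
\]
Now add $K(u,v)\le M/N$ and use $M\le\sqrt k$.
\end{proof}

The next lemma shows that the cycles predicted by $K_i$ are really there. Let $Z$
be the number of cycles of $\sigma$ of length at most $k$.

\begin{lemma}\label{lem:cycles}
For every $1\le i\le r+2$,
\[
 \E\Big[\mathbf 1_{\{i\text{ reached}\}}
 \big(\Lambda(K_i)-5-\E[Z\mid G_i]\big)^+\Big]\le8Mk\eta.
\]
\end{lemma}

\begin{proof}
Say that Alice speaks in round $i$, and condition on a record $F_{i-1}$ for which
that round is reached. Consider the closed walks $\omega$, up to rotation, that
are concatenations of possible $(i-1)$-links, have at most $k$ edges, meet $U_i$,
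and visit no vertex of $U_i$ twice.

For any concatenation $\omega$ of links, let $a(\omega)$ be the probability that
all of Alice's links in $\omega$ are present. Let $\tilde a(\omega)$ be the
product of their individual probabilities, counted with multiplicity. Define $b$
and $\tilde b$ likewise for Bob. Let $\chi(\omega)$ indicate that Alice's links in
$\omega$ are present. The closed walks above that are entirely present are
distinct cycles of $\sigma$. So
\[
 \E[Z\mid G_i]\ge\sum_\omega\chi(\omega)b(\omega).
\]
We compare this with $\tilde Z=\sum_\omega\chi(\omega)\tilde b(\omega)$.
Averaging over $X$,
\begin{equation}\label{eq:closing}
 \E\big[(\tilde Z-\E[Z\mid G_i])^+\ \big|\ F_{i-1}\big]
 \le\sum_\omega a\,(\tilde b-b)^+
 \le\sum_\omega|a-\tilde a|\,\tilde b+\sum_\omega\tilde a\,|\tilde b-b|.
\end{equation}
In the first sum on the right, delete one of Bob's unannounced links from each
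$\omega$. This leaves an open walk $\omega'$ with the same values of $a$ and
$\tilde a$. By \eqref{eq:flat}, the links that could close a given $\omega'$ have
total probability at most $2M/n$. Also, $a(\omega')\tilde b(\omega')$ and
$\tilde a(\omega')\tilde b(\omega')$ are the probabilities that two kinds of mixed
walks begin with $\omega'$. Grouping the open walks by start and length bounds the
sum by $(2M/n)\,k\sum_u2\epsilon_i(u)$.

In the second sum, delete one of Alice's $(i-1)$-links instead. These satisfy
\eqref{eq:flat} for round $i-1$, and that round did not change their law. We get
the same bound. By Lemma~\ref{lem:markov}, the expectation of \eqref{eq:closing}
is at most $8Mk\eta$.

It remains to show that $\tilde Z\ge\Lambda(K)-5$, where $K=K_i$ and $N=N_i$. The
quantity $\tr K^t$ is the total weight of the rooted closed ideal walks with $t$
of Bob's $i$-links. Each $\omega$ counted in $\tilde Z$ that has $t$ such links
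appears there $t$ times. We bound the weight of the remaining walks.

The walks that repeat a vertex of $U_i$ have weight at most $t^2M^2/N$, because
$\sum_uK^j(u,u)K^{t-j}(u,u)\le M^2/N$ for $0<j<t$. For the long walks, let $L(u)$
be the expected number of edges in the first two $i$-links of the ideal walk from
$u$. By double stochasticity, $\sum_uL(u)$ is the expected total length of all
$i$-links, which is at most $2n$. For $t\ge2$, rotational symmetry bounds the sum
of weight times length over the closed walks by
$t\,(M/N)\sum_uL(u)\le4tM$. So those with more than $k$ edges have weight at most
$4tM/k$. Altogether,
\[
 \tilde Z\ge\Lambda(K)-\sum_{t\le k/M}\Big(\frac{tM^2}N+\frac{4M}k\Big)
 \ge\Lambda(K)-5.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
If $s<6$, or if $k$ is below an absolute constant, the claim follows from the
lower bound in Theorem~\ref{thm:one}. So let $s\ge6$ and let $k$ be large. Put
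$M=k^{1/1000}$. In step 2, the speaker halts exactly when $K_i$ is slow. Let
$p_{\rm slow}$ be the probability that this ever happens.

The event of halting in step 2 of round $i$ is determined by $G_i$. The event of
never halting is determined by $G_{r+2}$. These events are disjoint, and their
total probability is $1-p_{\rm size}$. On each of them, we take the expectation
of $Z$ given the corresponding view. Fact~\ref{fact:cycles} and
Lemmas~\ref{lem:matrix} and~\ref{lem:cycles} give
\[
 1+\ln k\ge\E Z\ge(1-p_{\rm size})(\ln k-4\ln M-25)
 +p_{\rm slow}\big(\tfrac12\ln k-2\ln M\big)-o(1).
\]
Since $p_{\rm size}\le0.006$ and $k$ is large, it follows that
$p_{\rm slow}\le0.1$.

In a round that does not halt, $K_i$ is not slow. By
Lemma~\ref{lem:matrix}(iii), the ideal walk from $w_i$ enters any given link of
the speaker at most $8k/n$ times in expectation within $k$ steps. Each entry into
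a link announced in this round gives at most two hits. By \eqref{eq:D},
\[
 \E H\le\frac{16k}{n}\E D+k^2\eta\le48\delta s+o(1).
\]
By Lemma~\ref{lem:end}, the protocol is correct with probability at most
$0.1+102\delta+o(1)<2/3$. So a correct protocol must have cost above
$\delta(s/k)\,n\log M=\Omega((s/k)\,n\log k)$.
\end{proof}

\subsubsection{Fewer than $\sqrt k$ rounds}

We now take $M=n^{1/100}$ and never halt in step 2. Let $u,v\in U_i$ lie on the
listener's and the speaker's side, respectively. Let $R_i(u,v)$ be the expected
number of times, given $G_i$, that the ideal walk from $u$ arrives at $v$ within
$k$ steps, having used at least $i$ of the listener's $i$-links. Put
\[
 e_i=\E\Big[\mathbf 1_{\{i\text{ reached}\}}\,
 \frac1n\sum_{u,v}\big(R_i(u,v)-k/n\big)^+\Big].
\]

\begin{lemma}\label{lem:cone}
For every $1\le i\le r+2$ we have $e_i=O(M^2k^2\sqrt\eta)$.
\end{lemma}

\begin{proof}
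In round $1$ the listener's links are uniform edges, so $e_1=0$. Let $i\ge2$, say
that Alice speaks, and condition on a record $F_{i-1}$ for which round $i$ is
reached. Let $Q(y,x)$ be the probability that Bob's $i$-link from $y$ ends at $x$.
This matrix is doubly stochastic with entries at most $2M/n$.

For $x\in V_A\cap U_i$ and $y\in V_B\cap U_i$, count the arrivals at $y$ of a
mixed walk from $x$ that occur within $k$ steps and after at least $i-1$ of
Alice's $(i-1)$-links. We consider three expectations of this count:
\begin{itemize}
\item $S^A(x,y)$, given $X$, for the walk that is true only for Alice;
\item $S^B(x,y)$, given $Y$, for the walk that is true only for Bob;
\item $S^0(x,y)$, for the entirely fresh walk.
\end{itemize}
The matrix $S^B$ is a submatrix of $R_{i-1}$. Deleting the first and last links
of a walk counted in $R_i$ leaves a walk counted in $S^A$. So, entrywise,
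\begin{equation}\label{eq:peel}
 R_i\le QS^AQ.
\end{equation}

We claim that $QS^AQ$ is concentrated around $QS^0Q$. Fix $u$ and $v$, and start
a walk at a vertex drawn from $Q(u,\cdot)$. Let $\varphi$ be the sum of $nQ(y,v)$
over its counted arrivals $y$, so that $0\le\varphi\le2Mk$. Put
$\xi=n(QS^AQ)(u,v)$ and $\xi_0=n(QS^0Q)(u,v)$. Consider a pair of walks with
independent starts, and values $\varphi,\varphi'$. The mean of
$(\varphi-\xi_0)(\varphi'-\xi_0)$ is $\E_X(\xi-\xi_0)^2$ if the walks are true only
for Alice. It is zero if they are entirely fresh. Hence
\[
 \E_X(\xi-\xi_0)^2\le2(2Mk)^2\Big(\frac{2M}n\Big)^2\sum_{x,x'}\epsilon_i(x,x').
\]
We now average over records, counting zero when round $i$ is not reached.
Lemma~\ref{lem:markov} and Cauchy--Schwarz give
\begin{equation}\label{eq:conc}
 \E\,\frac1n\sum_{u,v}\big|(QS^AQ-QS^0Q)(u,v)\big|=O(M^2k\sqrt\eta).
\end{equation}
Since $Q$ is doubly stochastic, convexity gives
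\begin{equation}\label{eq:convex}
 \sum_{u,v}\big((QS^0Q)(u,v)-k/n\big)^+\le\sum_{x,y}\big(S^0(x,y)-k/n\big)^+.
\end{equation}
Finally, $\sum_y|S^0(x,y)-\E_YS^B(x,y)|\le2k\epsilon_i(x)$. By convexity again,
the right side of \eqref{eq:convex}, divided by $n$, has expectation at most
$e_{i-1}+2k\eta$. Together with \eqref{eq:peel} and \eqref{eq:conc}, this gives
$e_i\le e_{i-1}+O(M^2k\sqrt\eta)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
For the upper bound, Alice sends $X$ and Bob sends the answer. For the lower
bound, note that $2\le r\le\sqrt k/10$ implies $s\ge k/2\ge6$.

Consider the speaker's $i$-links on the ideal walk from $w_i$. The first $i$ of
them give at most $2i$ hits. The first one ends at a vertex $u$ that takes each
value with probability at most $2M/n$. Every link after the first $i$ is entered
after at least $i$ listener's links, counted from $u$. So these entries are
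counted by $R_i(u,\cdot)$. Writing $R_i\le k/n+(R_i-k/n)^+$, we get
\[
 \E H_i\le2i+\frac{2k}n\E D_i+4Me_i+k\eta.
\]
We sum over $i\le r+1$, using \eqref{eq:D}, Lemma~\ref{lem:cone} and
$M^3k^3\sqrt\eta=o(1)$. This gives
\[
 \E H\le3r^2+6\delta s+o(1)\le(0.06+6\delta)s+o(1).
\]
By Lemma~\ref{lem:end}, the protocol is correct with probability at most
$0.12+18\delta+o(1)<2/3$. So a correct protocol must have cost above
$\delta(s/k)\,n\log M=\Omega(n\log n)$.
\end{proof}

\section{Colourings \& matching protocols}

In this section $X$ and $Y$ are arbitrary functions. We bound expected costs.
Aborting at ten times the expectation gives a worst-case bound and adds at most
$0.1$ to the error. The same applies to the number of messages. Let $d\le k$ be
largest such that $z_0,\dots,z_{d-1}$ are distinct. Once the path up to $z_d$ is
public, so is $z_k$.

The first two protocols are variants of those in \cite{NW93,KNTZ07}.

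\begin{lemma}\label{lem:up1}
For $3\le k\le\sqrt n$, $\Rc^{k-1}(\bPC)=O((n/k)\log k)$.
\end{lemma}

\begin{proof}
Give vertex $v$ the colour $v\bmod 2k^2$, which determines its parity. Let $P$ be
a public set containing each vertex of $V_A$ independently with probability
$\min(1,20/k)$. Message $t$ contains $z_t$. The first message also contains the
colour of $X(u)$ for every $u\in P$.

Suppose $z_t\in P$ for an even $t$ with $2\le t\le k-1$. Then the sender of
message $t$ knows the colour of $z_{t+1}$. From the first such time on, the sender
of message $j$ appends the colour of $z_{j+1}$. She also appends the colour of
$\sigma(v)$ for each of her vertices $v$ of that colour. The next sender knows
$z_{j+1}$, and so learns the colour of $z_{j+2}$. Thus message $k-1$ reveals the
parity of $z_k$.

If $d<k$, the answer is known anyway. Otherwise there are at least $k/4$
independent chances to meet $P$, so the protocol fails with probability at most
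$e^{-5}$. Its expected cost is $O((n/k)\log k+k\log n)=O((n/k)\log k)$.
\end{proof}

From now on $k\le n^{1/100}$ and $q=\lceil k\log n\rceil$.

\begin{lemma}\label{lem:up2}
For $1\le s\le k/100$, $\Rc^{k-s}(\PC)=O((s/k)\,n\log q)$.
\end{lemma}

\begin{proof}
Use the colours $v\bmod q$, and let $P$ have density $100s/k$. As before, the
players follow the path, and Alice first sends the colour of $X(u)$ for every
$u\in P$. The first $s$ times that Bob names a vertex $u\in P$, he also sends $Y$
on the whole colour class of $X(u)$. Alice can then advance three steps in one
message. The expected cost is
$O((s/k)\,n\log q+s(n/q)\log n+k\log n)=O((s/k)\,n\log q)$.

If $d\le k-s$, the players finish in time. Otherwise the vertices $z_t$ with $t$
even and $2\le t\le0.9k$ are distinct, and at least $40s$ of them lie in $P$ in
expectation. By Chebyshev's inequality, at least $2s$ do with probability above
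$0.9$. Each shortcut skips only one such vertex. So $s$ shortcuts occur, and they
save $2s$ messages.
\end{proof}

\begin{lemma}\label{lem:up3}
$\PC$ has a bounded-error protocol with $O(\sqrt k)$ messages and $O(n\log q)$
bits.
\end{lemma}

\begin{proof}
Let $h$ be the power of two in $[\sqrt k,2\sqrt k)$, and let $\ell=4h$. The
protocol has three phases.

\emph{Sampling.} The players pick $q$ independent uniform public vertices, and
follow all of them in parallel for $2\ell$ steps. Let $P$ be the set of vertices
met at steps $0,\dots,\ell$. From any vertex of $P$, the next $\ell$ steps are
public. Every $v$ with $v\in P$ or $\sigma(v)\in P$ becomes a \emph{leader}, and
the players publish the set of leaders. This takes $O(h)$ messages and
$O(q\ell\log n+n)=O(n)$ bits.

\emph{Colouring.} Each leader gets an independent uniform public colour in $[q]$.
There are stages $j=0,\dots,\log h$. In stage $j$, every vertex tosses a public
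coin with heads probability $2^j/h$, and the uncoloured vertices with heads become
leaders. Then come $2h/2^j$ messages. In each, the sender lists her uncoloured
vertices whose successors are coloured, together with those colours, which they
inherit.

After the last stage every vertex is coloured. The phase has at most $\ell$
messages. So each vertex reaches the leader whose colour it inherited within
$\ell$ steps, through vertices of that colour. Each vertex is listed at most once.
If the lists have sizes $n_1,n_2,\dots$, concavity gives
$\sum_j\log\binom n{n_j}=O(n\log\ell)$. The phase therefore costs $O(n\log q)$
bits.

\emph{Hopping.} Let $z_t$ be the current vertex. If $z_t\in P$, advance $\ell$
steps without communication. Otherwise make a \emph{hop}: both players send all
pointers out of the vertices that have the colour of $z_t$, and advance to the
successor of its leader. Stop on reaching or passing $z_d$.

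We count the hops. At most $k/\ell+1$ of them end in $P$. Each remaining hop,
except possibly the last, passes a different vertex among $z_0,\dots,z_{d-1}$ that
was made a leader by a coin. Let $t\le d-2h$. The vertex $z_t$ stays uncoloured in
stage $j$ only if the $2h/2^j$ distinct vertices starting from $z_t$ all toss
tails. This has probability at most $e^{-2}$, independently for each stage. So a
coin makes $z_t$ a leader with probability at most
$\sum_je^{-2j}2^j/h\le2/h$. The expected number of hops is therefore
$O(h+k/h)=O(\sqrt k)$.

It remains to count the pointers sent in the hops. The leader $u$ passed by a hop
is not in $P$, because all predecessors of a vertex of $P$ are themselves leaders.
Let $n_u$ be the number of vertices that reach $u$ within $\ell$ steps. At most
$n_u$ vertices have $u$ as their leader, and
\[
 n_u\Pr[u\notin P]\le n_ue^{-qn_u/(2n)}\le2n/q.
\]
The leaders passed by the hops occupy distinct positions among
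$z_0,\dots,z_{k+\ell}$. Also, for each $t<k$, the expected number of vertices that
share the colour of $z_t$ but have a different leader is at most $2n/q$. So the
hops send $O(kn/q)$ pointers in expectation, which is $O(n)$ bits.
\end{proof}

Lemma~\ref{lem:up1} and Section~\ref{sec:one} prove Theorem~\ref{thm:one}.
Part (c) of Theorem~\ref{thm:main} follows from Lemma~\ref{lem:up2} when
$k-r\le k/100$, and from Lemma~\ref{lem:up3} otherwise. Parts (a) and (b) were
proved in Section~\ref{sec:many}.

\end{document}
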